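\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,a4wide}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{thm}[deff]{Theorem}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{lm}[deff]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[deff]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\pp}{\mathfrak p}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Loc}{{\sf Loc}}
\newcommand{\pr}{\mathscr P}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\LC}{\mathscr C}
\newcommand{\Leb}{\mathcal L^1}
\newcommand{\ent}{{\rm Ent}_{\mm}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\lip}{{\rm lip}}
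\newcommand{\supp}{{\rm supp}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{{\rm d}}

\title{Needle decomposition without dimension bounds and consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish the localization technique on metric measure spaces with Ricci curvature bounded from below and no upper bound on the dimension. The main results are:
\begin{itemize}
\item[i)] On every $\RCD(K,\infty)$ space, and more generally on every strong $\CD(K,\infty)$ space, any 1-Lipschitz function splits almost all of the space into single points and geodesics, and the conditional measures on the geodesics satisfy $\CD(K,\infty)$.
\item[ii)] The resulting localization property is preserved by convergence in concentration, even if the limit is branching.
\end{itemize}
We deduce the solution of the Monge problem between absolutely continuous measures, the sharp isoperimetric, Poincar\'e and log-Sobolev inequalities under curvature and diameter bounds, and a sharp dimension-free estimate for the distance of a function from the Lipschitz ones.

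The known proofs in the nonsmooth setting contract the measure towards a point and need a finite dimension. Their conclusion, taken literally, is false in infinite dimension. Our main tool is an approximation of the $L^1$ transport problem by quadratic ones in which each particle chooses its arrival time.
\end{abstract}

\tableofcontents

\section{Introduction}

Dimension-free estimates in geometry have been pursued from two opposite directions. One can let the dimension diverge and study what survives in the limit, which leads to Gromov's convergence in concentration \cite[Chapter $3\frac12$]{Gr99}. Or one can cut the space into thinner and thinner pieces until the problem becomes one dimensional. This is the localization method of Payne--Weinberger, Gromov--Milman and Kannan--Lov\'asz--Simonovits (\cite{PW60}, \cite{GM87}, \cite{KLS95}). The purpose of this paper is to make the second method available on the spaces produced by the first.

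Under a lower Ricci bound, these spaces are described by the $\CD(K,\infty)$ condition of Lott--Villani and Sturm (\cite{LV09}, \cite{St06}) and by its Riemannian version $\RCD(K,\infty)$ (\cite{AGS14}). The former passes to limits in concentration by a theorem of Funano and Shioya \cite{FS13}, the latter by one of Ozawa and Yokota \cite{OY19}. Gigli and Vincini \cite{GV24} then showed that the heat flow converges too, and with it most of the differential calculus. The limits can be infinite dimensional and need not be locally compact. While their analysis is well developed, they lack the tool behind most sharp geometric inequalities in finite dimension.

That tool is the needle decomposition. Klartag \cite{Kl17} realized that on Riemannian manifolds the needles are provided by optimal transport with the distance as cost, and Ohta \cite{Oh18} treated Finsler manifolds. Building on \cite{BC13} and \cite{Ca14}, Cavalletti and Mondino reached nonsmooth spaces. We recall their result informally.

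\begin{thm}[\cite{CM17a}, see also \cite{CMi21}]\label{thm:CM}
Let $\X$ be an essentially non-branching $\CD(K,N)$ space with $1<N<\infty$ and let $u$ be 1-Lipschitz. Up to a negligible set, the points $x$ such that $|u(x)-u(y)|=\sfd(x,y)$ for some $y\ne x$ are partitioned into geodesics, and the conditional measures on these geodesics have $\CD(K,N)$ densities.
\end{thm}

Among its consequences are the L\'evy--Gromov inequality \cite{CM17a}, a long list of sharp functional inequalities \cite{CM17b} and the globalization of the $\CD(K,N)$ condition \cite{CMi21}. To our knowledge the case $N=\infty$ has remained open, apart from finite dimensional weighted manifolds. For instance, the Gaussian isoperimetric inequality on $\RCD(K,\infty)$ spaces was obtained by semigroup methods \cite{AM16}. The Monge problem was solved for $N<\infty$ \cite{Ca14} and, through finite dimensional approximation, on the Wiener space \cite{Ca12}.

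The restriction on $N$ is not a technicality. In Theorem \ref{thm:CM}, branching points are discarded and the conditional measures are shown to have a density by shrinking sets towards a point, with a loss of volume controlled by $N$. For $N=\infty$ there is no such control, and the statement itself fails.

\begin{rmk}[The finite dimensional statement is false for $N=\infty$]\label{rmk:gauss}
Let $\X=\ell^2$ and let $\mm$ be the product of the centred Gaussians of variances $2^{-i}$. As a limit of its finite dimensional marginals, this is an $\RCD(1,\infty)$ space. For $u(x)=\|x\|$ the geodesics in Theorem \ref{thm:CM} would be the half-lines from the origin. But by the law of large numbers $\frac1n\sum_{i\le n}2^ix_i^2\to1$ for $\mm$-a.e.\ $x$, and this happens at no more than one point of each half-line. Thus all the conditional measures are Dirac masses.
\end{rmk}

In this paper we prove that this is the only new phenomenon. Conditional measures cannot have two atoms, or an atom together with a diffuse part, or a Cantor part, and branching can be removed with a negligible set. We work on strong $\CD(K,\infty)$ spaces (Definition \ref{def:strong}), a class which contains the $\RCD(K,\infty)$ spaces and the non-branching $\CD(K,\infty)$ ones.

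Given a 1-Lipschitz function $u$, we call \emph{$u$-line} a 1-Lipschitz curve $\gamma:I_\gamma\to\X$, defined on a nonempty open interval, such that $u(\gamma_s)=s$ for every $s$. Such a curve is an isometric embedding, and we write $\X_\gamma$ for its image.

\begin{thm}[Needle decomposition]\label{thm:main}
Let $(\X,\sfd,\mm)$ be a strong $\CD(K,\infty)$ space and let $u:\X\to\R$ be 1-Lipschitz. Then there are a Borel set $Z\subset\X$, a Borel set $Q$ of $u$-lines whose images are disjoint from each other and from $Z$, a finite measure $\qq$ on $Q$ and $K$-convex functions $V_\gamma:I_\gamma\to\R$, jointly Borel in $(\gamma,s)$, such that:
\begin{enumerate}[i)]
\item $\displaystyle\mm=\mm|_Z+\int_Q\mm_\gamma\,\d\qq(\gamma)$, where $\mm_\gamma:=\gamma_\#\big(e^{-V_\gamma}\Leb|_{I_\gamma}\big)$;
\item two distinct points $x,y$ of the set of full measure $\X_0:=Z\cup\bigcup_{\gamma\in Q}\X_\gamma$ satisfy $|u(x)-u(y)|=\sfd(x,y)$ if and only if they lie on the same $\X_\gamma$.
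\end{enumerate}
\end{thm}

When $u$ is a Kantorovich potential the set $Z$ is harmless, and localization takes exactly the same form as in finite dimension.

\begin{thm}[Localization]\label{thm:loc}
Let $(\X,\sfd,\mm)$ be a strong $\CD(K,\infty)$ space. Let $f\in L^1(\mm)$ satisfy $\int f\,\d\mm=0$ and $\int|f|\,\sfd(\cdot,x_0)\,\d\mm<\infty$ for some $x_0\in\X$, and let $u$ maximize $\int fu\,\d\mm$ among 1-Lipschitz functions. Then, in the decomposition associated to $u$, we have $f=0$ $\mm$-a.e.\ on $Z$, and for $\qq$-a.e.\ $\gamma$
\[
\int f\,\d\mm_\gamma=0,\qquad\int_{\{u>s\}}f\,\d\mm_\gamma\ge0\quad\text{for every }s\in\R.
\]
\end{thm}

In Section \ref{sec:prel} we collect the results that we borrow from the literature.

In Section \ref{sec:lines} we study families of $u$-lines which spend no time in negligible sets. We show that there is a largest such family and that it carries the right densities. This rests on Cavalletti's observation \cite{Ca14} that translations along $u$-lines are optimal for the quadratic cost.

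Section \ref{sec:free} is the heart of the matter: it shows that this family is rich enough to carry every transport along $u$ between absolutely continuous measures. The curvature condition only concerns the quadratic cost, so we write
\begin{equation}\label{eq:mane}
\sfd=\min_{\tau>0}\Big(\frac{\sfd^2}{2\tau}+\frac\tau2\Big)
\end{equation}
and let $\tau$ range in a large finite set. The transport problem then splits into many quadratic ones, one for each arrival time $\tau$. The curvature condition controls each of them, but a priori the sum of the estimates diverges with the number of pieces. The point is that, if all particles leave together, those still travelling at a given time form a \emph{single} quadratic optimal plan. This allows us to sum the estimates with no loss. Formula \eqref{eq:mane} is the classical expression of the distance as a Ma\~n\'e potential, and was used for the Monge problem on manifolds in \cite{BB06}. The bounds that we obtain are related to the Euclidean estimates on transport densities in \cite{DEP04}.

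Theorems \ref{thm:main} and \ref{thm:loc} are proved in Section \ref{sec:proof}. In Section \ref{sec:stab} we show that, if needles are allowed to overlap, localization is stable under convergence in concentration. It therefore holds also on the branching limits of strong $\CD(K,\infty)$ spaces.

Section \ref{sec:app} contains some applications, namely:
\begin{itemize}
\item the existence of optimal maps for the distance cost;
\item the sharp isoperimetric, $p$-Poincar\'e and log-Sobolev inequalities in terms of $K$ and of the diameter;
\item a sharp, dimension-free, quantitative form of the Sobolev-to-Lipschitz property.
\end{itemize}
We make no claim about arbitrary branching $\CD(K,\infty)$ spaces. Distances are finite throughout, so the extended spaces that are related to Gromov's pyramids in \cite{GSV26} are not covered either.

\section{Preliminaries}\label{sec:prel}

\subsection{Some notation}

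A metric measure space $(\X,\sfd,\mm)$ is a complete and separable metric space with a nonzero Borel measure which is finite on bounded sets. It is \emph{normalized} if $\mm\in\pr(\X)$. We write $\Lip_L(\X)$ for the set of $L$-Lipschitz functions, $\lip\,g$ for the pointwise Lipschitz constant of $g$, and $|\mu|$ for the mass of a measure. We shall use without mention that an injective Borel map between standard Borel spaces has Borel image and Borel inverse \cite[Section 15.A]{Kec95}. For basic facts on optimal transport we refer to \cite{Vi09}.

A real function $V$ on an open interval is \emph{$K$-convex} if $V(s)-\frac K2s^2$ is convex. We denote by $\LC_K$ the set of $\omega\in\pr(\R)$ which are either Dirac masses or of the form $e^{-V}\Leb|_I$ with $V$ $K$-convex on $I$. By \cite{Bo75} this means that $e^{Ks^2/2}\omega$ is a log-concave measure, so that $\LC_K$ is weakly closed.

The following result will turn statements about couplings into pointwise ones.

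\begin{thm}[\cite{Ke84}, see {\cite[Proposition 2.1]{BGMS09}}]\label{thm:kellerer}
Let $\mu\in\pr(\X)$ and let $M\subset\X^2$ be a Borel set which is negligible for every coupling of $\mu$ with itself. Then $M\subset(N\times\X)\cup(\X\times N)$ for some $\mu$-negligible Borel set $N$.
\end{thm}

\subsection{Strong \texorpdfstring{$\CD$}{CD} spaces}

An \emph{optimal geodesic plan} is a finite measure $\pi$ on constant speed geodesics $\sigma:[0,1]\to\X$ such that the law of $(\sigma_0,\sigma_1)$ has finite second moments and is optimal for the cost $\sfd^2$. The restrictions of $\pi$ to Borel sets are optimal as well, and so is the law of $(\sigma_s,\sigma_t)$ for all $s,t$. We write $(\sigma_t)_\#\pi$ for the law of $\sigma_t$. As usual $\ent(\rho\mm):=\int\rho\log\rho\,\d\mm$, and $\ent(\mu):=+\infty$ if $\mu\not\ll\mm$.

\begin{deff}\label{def:strong}
$\X$ is a \emph{strong $\CD(K,\infty)$ space} if any $\mu_0,\mu_1\in\pr_2(\X)$ with finite entropy are joined by an optimal geodesic plan, and for every such plan $\pi$ the measures $\mu_t:=(\sigma_t)_\#\pi$ satisfy
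\begin{equation}\label{eq:CD}
\ent(\mu_t)\le(1-t)\ent(\mu_0)+t\,\ent(\mu_1)-\frac K2t(1-t)W_2^2(\mu_0,\mu_1).
\end{equation}
\end{deff}

This holds on $\RCD(K,\infty)$ spaces (\cite{AGS14}, \cite{DS08}) and on non-branching $\CD(K,\infty)$ spaces (\cite{Gi12}). We shall rely on the following theorem of Rajala and Sturm.

\begin{thm}[\cite{RS14}]\label{thm:RS}
On a strong $\CD(K,\infty)$ space, between two absolutely continuous measures in $\pr_2(\X)$ there is only one optimal coupling for the cost $\sfd^2$, and it is induced by a map.
\end{thm}

By symmetry, under such a coupling each of the two points is a.e.\ a Borel function of the other. The next consequence is well known.

\begin{lm}\label{lm:pointwise}
Let $\X$ be a strong $\CD(K,\infty)$ space and let $\pi$ be an optimal geodesic plan with $(\sigma_0)_\#\pi,(\sigma_1)_\#\pi\ll\mm$. Then for every $t\in[0,1]$ we have $(\sigma_t)_\#\pi=\rho_t\mm$ for some $\rho_t$, and $\pi$-a.e.
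\begin{equation}\label{eq:pointwise}
\log\rho_t(\sigma_t)\le(1-t)\log\rho_0(\sigma_0)+t\log\rho_1(\sigma_1)-\frac K2t(1-t)\,\sfd^2(\sigma_0,\sigma_1).
\end{equation}
\end{lm}

\begin{proof}
Split $\pi$ into countably many plans whose endpoint marginals have bounded density and bounded support. Applying \eqref{eq:CD} to each of them we get $(\sigma_t)_\#\pi\ll\mm$. By Theorem \ref{thm:RS}, for rational $s$ the point $\sigma_s$ is a.e.\ a function of $\sigma_t$. Hence the evaluations at times $0,t,1$ are injective on a Borel set $G$ of full measure.

Let $B\subset G$ be a bounded set of geodesics, of positive measure, on which the three logarithms in \eqref{eq:pointwise} are bounded. By injectivity, for $s=0,t,1$ and a.e.\ $\sigma\in B$ the density of $(\sigma_s)_\#(\pi|_B)$ at $\sigma_s$ is $\rho_s(\sigma_s)$. Thus \eqref{eq:CD} for $\pi|_B/\pi(B)$ is the average of \eqref{eq:pointwise} over $B$. Since $B$ is arbitrary, the claim follows.
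\end{proof}

\subsection{Convergence in concentration}

We refer to \cite{Gr99} and \cite{GV24} for the definition. All we need is the following property.

\begin{prop}[\cite{FS13}, see {\cite[Section 2.2]{GV24}}]\label{prop:conc}
Let the normalized spaces $(\X_n,\sfd_n,\mm_n)$ converge in concentration to $(\X,\sfd,\mm)$. Then there are Borel maps $p_n:\X_n\to\X$, Borel sets $K_n\subset\X_n$ and numbers $\eps_n\downarrow0$ such that:
\begin{enumerate}[i)]
\item $(p_n)_\#\mm_n\rightharpoonup\mm$;
\item $\mm_n(K_n)\ge1-\eps_n$, and $\sfd(p_n(x),p_n(y))\le\sfd_n(x,y)+\eps_n$ for $x,y\in K_n$;
\item for any $u_n\in\Lip_1(\X_n)$ there are $v_n\in\Lip_1(\X)$ such that $u_n-v_n\circ p_n\to0$ in $\mm_n$-measure.
\end{enumerate}
\end{prop}

\section{Diffuse families of lines}\label{sec:lines}

In this section and the next two we fix a strong $\CD(K,\infty)$ space, a probability measure $\mm'$ equivalent to $\mm$, and $u\in\Lip_1(\X)$. We put
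\[
\Gamma:=\{(x,y)\in\X^2:\ u(y)-u(x)=\sfd(x,y)\}.
\]
This is a closed and transitive relation. By completeness, a $u$-line extends continuously to the finite endpoints of its domain, and then by constants to all of $\R$. In this way the set $\G$ of $u$-lines is a Borel subset of $[-\infty,\infty]^2\times C(\R;\X)$. We write $\G_J$ for the set of lines with domain $J$.

\begin{deff}
The \emph{occupation measure} of a finite measure $\eta$ on $\G$ is
\[
\nu_\eta:=\int\gamma_\#(\Leb|_{I_\gamma})\,\d\eta(\gamma).
\]
We say that $\eta$ is \emph{diffuse} if $\nu_\eta\ll\mm$. The \emph{trace} of $\eta$ on an open interval $J$ is the image of $\eta|_{\{J\subset I_\gamma\}}$ under $\gamma\mapsto\gamma|_J$.
\end{deff}

If $\eta$ is diffuse, then so are its traces and all finite measures $\eta'\ll\eta$.

\subsection{Uniqueness and convexity}

\begin{lm}\label{lm:diffuse}
Let $J$ be a bounded open interval and let $\eta$ be a diffuse measure on $\G_J$, with $\nu_\eta=\rho\mm$. Then:
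\begin{enumerate}[i)]
\item there is a Borel map $g:\X\to\G_J$ such that $g(\gamma_s)=\gamma$ for $\eta\otimes\Leb$-a.e.\ $(\gamma,s)$;
\item for $\eta$-a.e.\ $\gamma$, the function $s\mapsto\log\rho(\gamma_s)$ agrees a.e.\ on $J$ with a $K$-convex function.
\end{enumerate}
\end{lm}

\begin{proof}
We can assume that $\nu_\eta$ has finite second moment, after multiplying $\eta$ by a positive function $w(\gamma)$. This does not affect (i), and by (i) it only adds $\log w(\gamma)$ to the function in (ii).

For $0<\delta<\Leb(J)$, let $\pi_\delta$ be the law of the geodesic $t\mapsto\gamma_{s+t\delta}$ when $(\gamma,s)$ is distributed according to $\eta\otimes\Leb|_{J\cap(J-\delta)}$. Any coupling $\theta$ of its endpoint marginals satisfies
\[
\int\sfd^2\,\d\theta\ge\frac1{|\theta|}\Big(\int\big(u(y)-u(x)\big)\,\d\theta(x,y)\Big)^2=\delta^2|\theta|,
\]
so $\pi_\delta$ is optimal. Since $u(\gamma_s)=s$, its marginal at time $t$ is the restriction of $\rho\mm$ to the set where $u-t\delta\in J\cap(J-\delta)$.

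By Theorem \ref{thm:RS}, each of $\gamma_s$ and $\gamma_{s+\delta}$ is a.e.\ a function of the other. Using this for all rational $\delta$, we find a Borel set of pairs $(\gamma,s)$ of full measure on which $\gamma_s$ determines $s$ and the values of $\gamma$ on $(s+\mathbb Q)\cap J$. On this set the map $(\gamma,s)\mapsto\gamma_s$ is injective, which proves (i).

By \eqref{eq:pointwise} with $t=\frac12$ and Fubini's theorem, for $\eta$-a.e.\ $\gamma$ the a.e.\ finite function $W(s):=\log\rho(\gamma_s)-\frac K2s^2$ satisfies
\begin{equation}\label{eq:mid}
2W(s)\le W(s-h)+W(s+h)\qquad\text{for a.e.\ $(s,h)$ with $s\pm h\in J$.}
\end{equation}
Given $r>0$, choose $M$ with $\Leb(\{W>M\})<r$. If $s$ has distance at least $r$ from $\partial J$, then $W(s\pm h)\le M$ for a set of $h\in(0,r)$ of positive measure. So $W\le M$ at a.e.\ such $s$, and $W$ is locally essentially bounded from above. Writing \eqref{eq:mid} as $W(s+h)\ge2W(s)-W(s-h)$, for a fixed typical $s$, we see that it is also locally essentially bounded from below. The mollifications of $W$ are then continuous and midpoint convex, hence convex, and (ii) follows.
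\end{proof}

\subsection{The maximal family}

We now merge all diffuse measures into one.

\begin{prop}\label{prop:max}
There are a Borel set $T\subset\X$, a Borel map $q:T\to\G$ and a finite measure $\qq$ on $\G$ such that:
\begin{enumerate}[i)]
\item $\nu_\qq$ is equivalent to $\mm|_T$, and for $\qq$-a.e.\ $\gamma$ we have $\gamma_s\in T$ and $q(\gamma_s)=\gamma$ for a.e.\ $s\in I_\gamma$;
\item $\mm|_T=\int\gamma_\#(e^{-V_\gamma}\Leb|_{I_\gamma})\,\d\qq(\gamma)$, with $V_\gamma$ $K$-convex and jointly Borel;
\item if $\eta$ is diffuse, then for $\eta$-a.e.\ $\gamma$ we have $\gamma_s\in T$ for a.e.\ $s$, and $s\mapsto q(\gamma_s)$ is essentially constant on $I_\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\J$ be the family of bounded open intervals with rational endpoints.

\emph{Step 1: a fixed interval.} Let $J\in\J$. Diffuse measures are stable under countable sums of finite total mass. Hence among the diffuse measures on $\G_J$ there is one, call it $\eta_J$, which maximizes the $\mm'$-measure of the set where the density of the occupation measure is positive. Let $T_J\subset\{u\in J\}$ be this set, and let $g_J$ be the map given by Lemma \ref{lm:diffuse}. Then
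\begin{equation}\label{eq:coord}
\begin{gathered}
(\gamma,s)\mapsto\gamma_s\ \text{ and }\ x\mapsto(g_J(x),u(x))\ \text{ are a.e.\ inverse to each other,}\\
\text{and identify $\eta_J\otimes\Leb|_J$ with a measure equivalent to $\mm|_{T_J}$.}
\end{gathered}
\end{equation}
Let $\eta$ be any diffuse measure on $\G_J$. By maximality, $\nu_\eta$ is concentrated on $T_J$. The map given by Lemma \ref{lm:diffuse} for $\eta+\eta_J$ agrees with $g_J$ $\mm$-a.e.\ on $T_J$. Therefore
\begin{equation}\label{eq:univ}
\gamma_s\in T_J\ \text{ and }\ g_J(\gamma_s)=\gamma\quad\text{for $\eta\otimes\Leb$-a.e.\ $(\gamma,s)$;}\qquad\text{in particular }\eta\ll\eta_J.
\end{equation}

\emph{Step 2: changing the interval.} For $J,J'\in\J$ we claim that:
\begin{itemize}
\item[(a)] if $J'\subset J$, then a.e.\ $x\in T_J$ with $u(x)\in J'$ belongs to $T_{J'}$, and $g_{J'}(x)=g_J(x)|_{J'}$;
\item[(b)] if $J\cap J'\neq\emptyset$, then a.e.\ $x\in T_J\cap T_{J'}$ belongs to $T_{J\cup J'}$.
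\end{itemize}
Claim (a) follows from \eqref{eq:coord} and from \eqref{eq:univ} applied to the trace of $\eta_J$ on $J'$.

For (b), put $B:=(T_J\cap T_{J'})\setminus T_{J\cup J'}$. By (a), for a.e.\ $x\in B$ the lines $g_J(x)$ and $g_{J'}(x)$ agree on $J\cap J'$, so they can be glued into a line on $J\cup J'$. Let $\eta$ be the law of this line under $\mm'|_B$. Its traces on $J$ and $J'$ are absolutely continuous with respect to $\eta_J$ and $\eta_{J'}$, so $\eta$ is diffuse and \eqref{eq:univ} gives $\nu_\eta(B)=0$. On the other hand, by \eqref{eq:coord} and Fubini's theorem, for a.e.\ $x\in B$ the line $g_J(x)$ spends positive time in $B$. Thus $\mm(B)=0$.

We remove one negligible set from all the $T_J$'s, so that (a) and (b) hold at every point. Let $T:=\bigcup_JT_J$. For $x\in T$, the lines $g_J(x)$ with $x\in T_J$ form a family directed by extension, and we let $q(x)\in\G$ be their union. The map $q$ is Borel. Put $\qq:=q_\#(\mm'|_T)$.

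\emph{Step 3: $q$ is constant along lines.} Let $J\subset J'$ be in $\J$. By \eqref{eq:coord}, for a.e.\ $x\in T_{J'}$ almost every point $y$ of the line $g_{J'}(x)$ lies in $T_{J'}$ and satisfies $g_{J'}(y)=g_{J'}(x)$. By (a) it follows that, for $\eta_J\otimes\Leb\otimes\Leb$-a.e.\ $(\gamma,s,s')$,
\[
\gamma_s\in T_{J'}\quad\Longrightarrow\quad\gamma_{s'}\in T_{J'}\ \text{ and }\ g_{J'}(\gamma_{s'})=g_{J'}(\gamma_s).
\]
The roles of $s$ and $s'$ can be exchanged. Moreover, by (b), the intervals $J'\supset J$ suffice to determine $q$ on $T_J$. Hence
\begin{equation}\label{eq:const}
q(\gamma_s)=q(\gamma_{s'})\qquad\text{for $\eta_J\otimes\Leb\otimes\Leb$-a.e.\ $(\gamma,s,s')$.}
\end{equation}
Item (iii) follows by applying \eqref{eq:univ} and \eqref{eq:const} to the traces of $\eta$ on all $J\in\J$.

\emph{Step 4: conclusion.} By \eqref{eq:coord} and \eqref{eq:const}, for a.e.\ $x\in T_J$ almost every point $y$ of $g_J(x)$ lies in $T$ and satisfies $q(y)=q(x)$. This gives the second part of (i). The law of $g_J$ under $\mm'|_{T_J}$ is equivalent to $\eta_J$. So a Borel set is $\nu_\qq$-negligible if and only if it is $\nu_{\eta_J}$-negligible for every $J$, which gives the first part.

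The measure $\nu_\qq$ is finite on the sets where $u$ is bounded. Thus $\nu_\qq=\rho\mm$ with $0<\rho<\infty$ a.e.\ on $T$, and the formula in (ii) holds with $V_\gamma(s)=\log\rho(\gamma_s)$. By (i), the occupation measure of the trace of $\qq$ on $J\in\J$ is the restriction of $\rho\mm$ to $\{x\in T:\ u(x)\in J\subset I_{q(x)}\}$. So Lemma \ref{lm:diffuse} shows that, for $\qq$-a.e.\ $\gamma$, the function $V_\gamma$ has a $K$-convex representative on each $J\subset I_\gamma$, hence on $I_\gamma$. This representative is the limit of the local averages of $V_\gamma$, so it is jointly Borel.
\end{proof}

\section{A ``free arrival time'' procedure}\label{sec:free}

Nothing so far guarantees that $T$ is nonempty, and in Remark \ref{rmk:gauss} it is in fact negligible. The next theorem produces a diffuse family as soon as some mass can be moved along $\Gamma$ between absolutely continuous measures. For a line with bounded domain we write $I_\gamma=(a,b)$, where $a$ and $b$ depend on $\gamma$.

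\begin{thm}\label{thm:free}
Let $\pi$ be a nonzero finite measure concentrated on $\Gamma\cap\{x\ne y\}$, with marginals $\mu_0,\mu_1\ll\mm$. Then there are constants $C,\ell,R>0$, a bounded set $B\subset\X$ and a nonzero finite measure $\eta$ on $\G$, concentrated on lines contained in $B$ with $\ell\le b-a\le R$, such that
\begin{equation}\label{eq:ends}
(\gamma_a)_\#\eta\le\mu_0,\qquad(\gamma_b)_\#\eta\le\mu_1,
\end{equation}
and for every $t\ge0$
\begin{equation}\label{eq:bounds}
(\gamma_{a+t})_\#\big(\eta|_{\{b-a>t\}}\big)\le C\mm,\qquad(\gamma_{b-t})_\#\big(\eta|_{\{b-a>t\}}\big)\le C\mm.
\end{equation}
In particular, $\eta$ is diffuse.
\end{thm}

We first set up the approximation and then estimate it in two lemmata. Restricting $\pi$ and multiplying it by a small constant, we can assume that $\mu_0,\mu_1\le\mm$. We can also assume that they are concentrated on closed bounded sets $A_0,A_1$ with $\inf_{A_1}u-\sup_{A_0}u\ge\ell>0$. Fix $R>\operatorname{diam}(A_0\cup A_1)$. Then $\ell\le\sfd\le R$ on $A_0\times A_1$, and all geodesics from $A_0$ to $A_1$ lie in a closed bounded set $B$.

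For $n\ge1$ put
\[
\Theta_n:=\Big\{\ell+\frac jn(R-\ell):\ j=0,\dots,n\Big\},\qquad c_n(x,y):=\min_{\tau\in\Theta_n}\Big(\frac{\sfd^2(x,y)}{2\tau}+\frac\tau2\Big).
\]
Since $\frac{\sfd^2}{2\tau}+\frac\tau2=\sfd+\frac{(\sfd-\tau)^2}{2\tau}$, we have
\begin{equation}\label{eq:cn}
\sfd\le c_n\le\sfd+\frac{R^2}{2\ell n^2}\qquad\text{on }A_0\times A_1.
\end{equation}

Take a $c_n$-optimal coupling of $\mu_0$ and $\mu_1$, and split it according to the least $\tau$ which attains the minimum in $c_n$. Let $\mu_0^\tau,\mu_1^\tau$ be the marginals of the piece corresponding to $\tau$. They have bounded density and bounded support, so they are joined by an optimal geodesic plan $\eta^\tau$. We parametrize its geodesics on $[0,\tau]$ and keep them constant on $[\tau,R]$. Define
\[
\eta_n:=\sum_{\tau\in\Theta_n}\delta_\tau\otimes\eta^\tau\quad\text{on}\quad[\ell,R]\times C([0,R];\X),\qquad\mathcal A(\tau,\sigma):=\frac{\sfd^2(\sigma_0,\sigma_\tau)}{2\tau}+\frac\tau2.
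\]
By construction $\int\mathcal A\,\d\eta_n$ does not exceed the optimal $c_n$-cost, while $\mathcal A(\tau,\sigma)\ge c_n(\sigma_0,\sigma_\tau)$ for $\tau\in\Theta_n$. Hence
\begin{equation}\label{eq:opt}
\text{the law of $(\sigma_0,\sigma_\tau)$ is $c_n$-optimal, and}\quad\mathcal A(\tau,\sigma)=c_n(\sigma_0,\sigma_\tau)\quad\eta_n\text{-a.e.}
\end{equation}

The first lemma says that the position of a travelling particle determines its starting point, \emph{regardless of its arrival time}.

\begin{lm}\label{lm:common}
For every $t\in(0,R)$ there is a Borel map $\Psi_t:\X\to\X$ such that $\sigma_0=\Psi_t(\sigma_t)$ for $\eta_n$-a.e.\ $(\tau,\sigma)$ with $\tau>t$.
\end{lm}

\begin{proof}
For $\tau>t$ and any $x\in\X$, the triangle and Cauchy--Schwarz inequalities give
\[
c_n(x,\sigma_\tau)\le\frac{\sfd^2(x,\sigma_\tau)}{2\tau}+\frac\tau2\le\frac{\sfd^2(x,\sigma_t)}{2t}+\frac{\sfd^2(\sigma_t,\sigma_\tau)}{2(\tau-t)}+\frac\tau2.
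\]
For $x=\sigma_0$ both inequalities are equalities, by \eqref{eq:opt} and because $\sigma$ is a constant speed geodesic on $[0,\tau]$. Subtracting, for $\eta_n$-a.e.\ $(\tau,\sigma)$ with $\tau>t$ we get
\begin{equation}\label{eq:key}
c_n(x,\sigma_\tau)-c_n(\sigma_0,\sigma_\tau)\le\frac{\sfd^2(x,\sigma_t)-\sfd^2(\sigma_0,\sigma_t)}{2t}\qquad\text{for every }x\in\X.
\end{equation}
Notice that $\tau$ does not appear on the right hand side.

By \eqref{eq:opt}, outside a negligible set the pairs $(\sigma_0,\sigma_\tau)$ form a $c_n$-cyclically monotone set. Take finitely many such $(\tau_i,\sigma^i)$ with $\tau_i>t$, indexed cyclically, and sum \eqref{eq:key} for $\sigma=\sigma^i$ and $x=\sigma_0^{i+1}$. This gives $\sum_i\sfd^2(\sigma_0^i,\sigma_t^i)\le\sum_i\sfd^2(\sigma_0^{i+1},\sigma_t^i)$. So the law of $(\sigma_0,\sigma_t)$ under $\eta_n|_{\{\tau>t\}}$ is concentrated on a $\sfd^2$-cyclically monotone set, and is optimal. Its marginals are absolutely continuous, by Lemma \ref{lm:pointwise} applied to each $\eta^\tau$. Theorem \ref{thm:RS} concludes the proof.
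\end{proof}

Let $\rho_t^\tau$ be the density of $(\sigma_t)_\#\eta^\tau$ for $t\in[0,\tau]$. We choose nonnegative representatives such that $\sum_\tau\rho_0^\tau\le1$ and $\sum_\tau\rho_\tau^\tau\le1$ everywhere. The \emph{compression} of a particle is
\[
r(\tau,\sigma):=\frac{\rho_\tau^\tau(\sigma_\tau)}{\rho_0^\tau(\sigma_0)},
\]
and it is $\eta_n$-a.e.\ positive and finite. Put $\kappa:=e^{|K|R^2/8}$.

\begin{lm}\label{lm:sum}
Let $t\in(0,R)$, $\theta>0$ and let $E\subset\{\tau>t\}$ be Borel.
\begin{enumerate}[i)]
\item If $r^{t/\tau}\le\theta$ on $E$, then $(\sigma_t)_\#(\eta_n|_E)\le\kappa\theta\,\mm$.
\item If $r^{-t/\tau}\le\theta$ on $E$, then $(\sigma_{\tau-t})_\#(\eta_n|_E)\le\kappa\theta\,\mm$.
\end{enumerate}
\end{lm}

\begin{proof}
By Lemmata \ref{lm:pointwise} and \ref{lm:common}, $\eta_n$-a.e.\ on $E$ we have
\[
\rho_t^\tau(\sigma_t)\le\kappa\,\rho_0^\tau(\sigma_0)\,r^{t/\tau}\le\kappa\theta\,\rho_0^\tau(\Psi_t(\sigma_t)).
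\]
So the contribution of a given $\tau$ to $(\sigma_t)_\#(\eta_n|_E)$ is concentrated on $\{\rho_t^\tau\le\kappa\theta\,\rho_0^\tau\circ\Psi_t\}$. It is also bounded by $\rho_t^\tau\mm$, hence its density is at most $\kappa\theta\,\rho_0^\tau\circ\Psi_t$. Since $\Psi_t$ does not depend on $\tau$, the total density is at most $\kappa\theta\,\big(\sum_\tau\rho_0^\tau\big)\circ\Psi_t\le\kappa\theta$. This proves (i).

The cost $c_n$ is symmetric. Thus \eqref{eq:opt} and Lemma \ref{lm:common} also hold for the reversed curves $t\mapsto\sigma_{\tau-t}$, whose compression is $1/r$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
We start by showing that the compression is controlled from both sides, uniformly in $n$. The reason is that particles which expand too much would not fit in $B$. Let $M\ge1$ and $t=\ell/2$. On $\{r<1/M\}$ we have $r^{t/\tau}\le M^{-\ell/(2R)}$, so Lemma \ref{lm:sum}(i) gives
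\[
\eta_n(\{r<1/M\})\le\kappa\,M^{-\ell/(2R)}\,\mm(B).
\]
Lemma \ref{lm:sum}(ii) gives the same bound for $\eta_n(\{r>M\})$. We can therefore fix $M$, independently of $n$, so that $\eta_n':=\eta_n|_{\{1/M\le r\le M\}}$ has mass at least $|\pi|/2$. Put $C:=\kappa M$. By Lemma \ref{lm:sum} again, and since $\mu_0,\mu_1\le\mm$, for every $t\ge0$ we have
\begin{equation}\label{eq:boundsn}
(\sigma_t)_\#\big(\eta_n'|_{\{\tau>t\}}\big)\le C\mm,\qquad(\sigma_{\tau-t})_\#\big(\eta_n'|_{\{\tau>t\}}\big)\le C\mm.
\end{equation}

All the curves are $R/\ell$-Lipschitz, and $(\sigma_t)_\#\eta_n'\le C\mm|_B+\mu_1$ for every $t$. Given $\eps>0$ and a dense sequence of times $(t_j)$, we can thus find compact sets $H_j$ with $\eta_n'(\{\sigma_{t_j}\notin H_j\})\le2^{-j}\eps$ for all $n$. The $R/\ell$-Lipschitz curves with $\sigma_{t_j}\in H_j$ for all $j$ form a compact set. So $(\eta_n')$ is tight, and a subsequence converges weakly to a measure $\eta$ with $|\eta|\ge|\pi|/2$.

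The limit is concentrated on pairs $(\tau,\sigma)$ such that $\sigma$ is a constant speed geodesic on $[0,\tau]$ contained in $B$. It satisfies $(\sigma_0)_\#\eta\le\mu_0$ and $(\sigma_\tau)_\#\eta\le\mu_1$. It also satisfies \eqref{eq:boundsn}, because the sets $\{\tau>t\}$ are open.

Finally, the function $\mathcal A(\tau,\sigma)-u(\sigma_\tau)+u(\sigma_0)$ is continuous and nonnegative. By \eqref{eq:opt}, \eqref{eq:cn} and the fact that $\pi$ is concentrated on $\Gamma$, its integral with respect to $\eta_n$ is at most
\[
\int c_n\,\d\pi-\int u\,\d(\mu_1-\mu_0)=\int(c_n-\sfd)\,\d\pi\le\frac{R^2|\pi|}{2\ell n^2}.
\]
Hence it vanishes $\eta$-a.e., which means that $\tau=\sfd(\sigma_0,\sigma_\tau)=u(\sigma_\tau)-u(\sigma_0)$. Shifting the parameter by $a:=u(\sigma_0)$ turns $\sigma|_{(0,\tau)}$ into a $u$-line, and we obtain \eqref{eq:ends} and \eqref{eq:bounds}. Integrating \eqref{eq:bounds} in $t$ gives $\nu_\eta\le CR\,\mm$.
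\end{proof}

\section{Proof of the decomposition}\label{sec:proof}

Let $T,q,\qq$ be as in Proposition \ref{prop:max}. We first check that every transport along $\Gamma$ between absolutely continuous measures follows the lines $q(x)$.

\begin{prop}\label{prop:plans}
Let $\pi$ be a finite measure concentrated on $\Gamma\cap\{x\ne y\}$, with absolutely continuous marginals. Then $x,y\in T$ and $q(x)=q(y)$ for $\pi$-a.e.\ $(x,y)$.
\end{prop}

\begin{proof}
Suppose not. The points of $\G$ are separated by countably many Borel sets. So $\pi$ gives positive mass to one of the rectangles
\begin{equation}\label{eq:rect}
(\X\setminus T)\times\X,\qquad\X\times(\X\setminus T),\qquad S\times(\X\setminus S),
\end{equation}
where $S=q^{-1}(S')$ for some Borel set $S'\subset\G$. Apply Theorem \ref{thm:free} to the restriction of $\pi$ to this rectangle, and let $\eta$ be the resulting measure. By \eqref{eq:ends}, the pair $(\gamma_a,\gamma_b)$ lies in the rectangle for $\eta$-a.e.\ $\gamma$.

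Let $F\subset\X$ be Borel, let $\varphi$ be bounded and Lipschitz, and let $t<\ell$. By \eqref{eq:bounds},
\[
\int|1_F(\gamma_{a+t})-1_F(\gamma_a)|\,\d\eta\le2C\|1_F-\varphi\|_{L^1(\mm|_B)}+t\,\Lip(\varphi)\,|\eta|.
\]
Therefore $1_F(\gamma_{a+t})\to1_F(\gamma_a)$ in $L^1(\eta)$ as $t\downarrow0$. In the same way, $1_F(\gamma_{b-t})\to1_F(\gamma_b)$.

Since $\eta$ is diffuse, Proposition \ref{prop:max}(iii) and Fubini's theorem show that, for a.e.\ $t<\ell$, we have $\gamma_{a+t},\gamma_{b-t}\in T$ and $q(\gamma_{a+t})=q(\gamma_{b-t})$ for $\eta$-a.e.\ $\gamma$. Let $t\downarrow0$ with $F=T$ and with $F=S$. We obtain that $\eta$-a.e.\ $\gamma_a,\gamma_b\in T$ and $1_S(\gamma_a)=1_S(\gamma_b)$. This rules out each of the rectangles \eqref{eq:rect}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:plans} and Theorem \ref{thm:kellerer} with $\mu=\mm'$, there is a negligible Borel set $N$ such that
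\begin{equation}\label{eq:N}
(x,y)\in\Gamma,\quad x\ne y,\quad x,y\notin N\qquad\Longrightarrow\qquad x,y\in T\ \text{ and }\ q(x)=q(y).
\end{equation}
Say that $s\in I_\gamma$ is \emph{good} for $\gamma$ if $\gamma_s\in T\setminus N$ and $q(\gamma_s)=\gamma$. By Proposition \ref{prop:max} there is a Borel set $Q$ of full $\qq$-measure such that, for each $\gamma\in Q$, a.e.\ $s$ is good and $V_\gamma$ is $K$-convex. Put $Z:=\X\setminus(T\cup N)$. Item (i) is then Proposition \ref{prop:max}(ii). It remains to check disjointness and (ii). Recall that $\Gamma$ is transitive and contains the diagonal.

Suppose that $\gamma,\gamma'\in Q$ and $(\gamma_s,\gamma'_{s'})\in\Gamma$. Choose $t<s$ good for $\gamma$ and $t'>s'$ good for $\gamma'$. Then $(\gamma_t,\gamma'_{t'})\in\Gamma$ and these two points are distinct, so \eqref{eq:N} gives $\gamma=\gamma'$. Thus distinct lines in $Q$ are disjoint, and no point of one is related to a point of the other. In particular, the union of their images is Borel.

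Suppose that $z\in Z$, $\gamma\in Q$ and $(z,\gamma_s)\in\Gamma$. Choosing a good $t>s$, we get from \eqref{eq:N} that $z\in T$, which is absurd. The case $(\gamma_s,z)\in\Gamma$ is symmetric. So $Z$ is disjoint from the lines in $Q$ and unrelated to them.

Lastly, two distinct points of $Z$ are unrelated by \eqref{eq:N}. This proves the `only if' part of (ii), and the `if' part is obvious.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Let $\pi$ be an optimal coupling of $f^-\mm$ and $f^+\mm$ for the cost $\sfd$. By Kantorovich duality it is concentrated on $\Gamma$. Its marginals are absolutely continuous and mutually singular, so it is concentrated on $\X_0^2\cap\{x\ne y\}$. By Theorem \ref{thm:main}(ii), for $\pi$-a.e.\ $(x,y)$ the two points lie on the same $\X_\gamma$ and $u(x)<u(y)$. In particular $f=0$ a.e.\ on $Z$.

Let $Q'\subset Q$ be Borel, $s\in[-\infty,\infty)$ and $E:=\{u>s\}\cap\bigcup_{\gamma\in Q'}\X_\gamma$. Then $\pi$-a.e.\ $x\in E$ implies $y\in E$, and for $s=-\infty$ the converse holds too. Hence $\int_Ef\,\d\mm\ge0$, with equality for $s=-\infty$. As $Q'$ is arbitrary, the conclusion holds for $\qq$-a.e.\ $\gamma$ and all rational $s$, and then for all $s$ by continuity.
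\end{proof}\section{Stability under convergence in concentration}\label{sec:stab}

A limit of non-branching spaces can be branching: think of a cube with the $\ell^p$ distance as $p\to\infty$. For this reason we now allow the needles to overlap, which makes no difference for functional inequalities. In this section all spaces are normalized.

\begin{deff}
Given $u\in\Lip_1(\X)$, a \emph{$(K,u)$-needle} is a measure $\nu\in\pr(\X)$ such that $u_\#\nu\in\LC_K$ and $\sfd(x,y)=|u(x)-u(y)|$ for all $x,y\in\supp\,\nu$.

A \emph{$K$-localization} of $f\in L^1(\mm)$ consists of a function $u\in\Lip_1(\X)$ and a measure $\pp\in\pr(\pr(\X))$ such that $\mm=\int\nu\,\d\pp(\nu)$ and $\pp$-a.e.\ $\nu$ is a $(K,u)$-needle with $\int f\,\d\nu=0$.

We say that $\X$ satisfies $\Loc(K)$ if every $f\in L^1(\mm)$ with zero mean has a $K$-localization.
\end{deff}

By completeness, $u$ maps the support of a needle isometrically onto the support of $u_\#\nu$. So a needle is either a Dirac mass or a measure $e^{-V}\Leb$, with $V$ $K$-convex, carried by a geodesic.

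\begin{thm}\label{thm:stab}
Every normalized strong $\CD(K,\infty)$ space satisfies $\Loc(K)$. If the spaces $\X_n$ satisfy $\Loc(K)$ and converge in concentration to $\X$, then $\X$ satisfies $\Loc(K)$.
\end{thm}

Both statements come from the following closure property.

\begin{lm}\label{lm:closure}
Let $\X_n,\X,p_n$ be as in Proposition \ref{prop:conc}, let $f\in L^1(\mm)$ and let each $f_n\in L^1(\mm_n)$ have a $K$-localization. Assume that for every $\eps>0$ there is $g\in C_b(\X)$ with
\[
\|f-g\|_{L^1(\mm)}\le\eps,\qquad\limsup_n\|f_n-g\circ p_n\|_{L^1(\mm_n)}\le\eps.
\]
Then $f$ has a $K$-localization.
\end{lm}

\begin{proof}
Let $(u_n,\pp_n)$ be a localization of $f_n$ and let $v_n$ be given by Proposition \ref{prop:conc}(iii). Adding constants to $u_n$ and $v_n$, we can assume that $v_n$ vanishes at a fixed point. Along a subsequence, $v_n$ converges uniformly on compact sets to some $u\in\Lip_1(\X)$. Since the measures $(p_n)_\#\mm_n$ are tight, $u_n-u\circ p_n\to0$ in measure. Hence
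\[
(u_n,p_n)_\#\mm_n\rightharpoonup(u,{\rm id})_\#\mm\qquad\text{on }\R\times\X.
\]
Let $\bar\pp_n$ be the law of $\omega=(u_n,p_n)_\#\nu$ under $\pp_n$. The barycentres of the $\bar\pp_n$'s are the measures displayed above. They are tight, so $(\bar\pp_n)$ is tight too, and a subsequence converges to some $\bar\pp$ with barycentre $(u,{\rm id})_\#\mm$. In particular $\bar\pp$-a.e.\ $\omega$ has the form $(u,{\rm id})_\#\nu$. Let $\pp$ be the law of $\nu$, so that $\int\nu\,\d\pp=\mm$.

As $\LC_K$ is closed, $u_\#\nu\in\LC_K$ for $\pp$-a.e.\ $\nu$. The functional
\[
\Phi(\omega):=\iint1\wedge\big(\sfd(x,x')-|s-s'|\big)^+\,\d\omega(s,x)\,\d\omega(s',x')
\]
is bounded and continuous, and $\int\Phi\,\d\bar\pp_n\le3\eps_n$ by Proposition \ref{prop:conc}(ii). So $\Phi=0$ $\bar\pp$-a.e., that is, $\sfd(x,x')\le|u(x)-u(x')|$ on $\supp\,\nu$. The opposite inequality holds because $u$ is 1-Lipschitz. Thus $\pp$-a.e.\ $\nu$ is a $(K,u)$-needle.

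Finally, for $\eps$ and $g$ as in the statement and along the subsequence,
\[
\int\Big|\int g\,\d\nu\Big|\,\d\pp=\lim_n\int\Big|\int(g\circ p_n-f_n)\,\d\nu\Big|\,\d\pp_n\le\eps.
\]
Therefore $\int|\int f\,\d\nu|\,\d\pp\le2\eps$ for every $\eps>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Lemma \ref{lm:closure}, applied with $\X_n=\X$ and $p_n={\rm id}$, shows that the functions having a $K$-localization form a closed subset of $L^1(\mm)$.

On a strong $\CD(K,\infty)$ space this subset contains all $f$ with zero mean and bounded support. Indeed, it is enough to take the normalizations of the measures $\mm_\gamma$ in Theorem \ref{thm:loc}, together with the Dirac masses at the points of $Z$.

On a limit space it contains all $f\in C_b(\X)$ with zero mean, by Lemma \ref{lm:closure} with $f_n:=f\circ p_n-\int f\circ p_n\,\d\mm_n$.

In both cases these functions are dense among those with zero mean.
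\end{proof}

\section{Some applications}\label{sec:app}

We begin with the Monge problem, which is now reduced to the real line.

\begin{thm}\label{thm:monge}
Let $\X$ be a strong $\CD(K,\infty)$ space and let $\mu_0,\mu_1\ll\mm$ be probability measures with finite first moment. Then there is a Borel map $S$ with $S_\#\mu_0=\mu_1$ and $\int\sfd(x,S(x))\,\d\mu_0=W_1(\mu_0,\mu_1)$.
\end{thm}

\begin{proof}
Let $u$ be a Kantorovich potential and $\pi$ an optimal coupling, so that $\pi$ is concentrated on $\Gamma\cap\X_0^2$. By Theorem \ref{thm:main}, $\pi$ does not move the points of $Z$, and it moves the other points forward along their own line.

Disintegrate the moving part, and the part at rest outside $Z$, with respect to $\gamma\in Q$. We obtain conditional probabilities $\mu_{0,\gamma},\mu_{1,\gamma}$ on $I_\gamma$, which are absolutely continuous by Theorem \ref{thm:main}(i). Their distribution functions satisfy $F_{1,\gamma}\le F_{0,\gamma}$. Hence the monotone rearrangement $S_\gamma:=F_{1,\gamma}^{-1}\circ F_{0,\gamma}$ sends $\mu_{0,\gamma}$ to $\mu_{1,\gamma}$ and satisfies $S_\gamma(s)\ge s$ for $\mu_{0,\gamma}$-a.e.\ $s$. It is also jointly Borel.

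Put $S:={\rm id}$ on $Z$ and $S(\gamma_s):=\gamma_{S_\gamma(s)}$. Then $S_\#\mu_0=\mu_1$ and $(x,S(x))\in\Gamma$ for $\mu_0$-a.e.\ $x$, so $S$ is optimal.
\end{proof}

We pass to sharp inequalities. For $D\in(0,\infty]$, let $\LC_{K,D}$ be the set of measures in $\LC_K$ which are not Dirac masses and whose support has length at most $D$. The Minkowski content of a Borel set $A$ is $\mm^+(A):=\liminf_{r\downarrow0}r^{-1}(\mm(A^r)-\mm(A))$, where $A^r$ is the open $r$-neighbourhood of $A$. For $v\in(0,1)$ and $p\in(1,\infty)$, let $\mathcal I_{K,D}(v)$, $\lambda_{p,K,D}$ and $\alpha_{K,D}$ be the largest constants for which the three inequalities below hold on all the one dimensional spaces $(\supp\,\omega,|\cdot|,\omega)$ with $\omega\in\LC_{K,D}$.

\begin{thm}\label{thm:ineq}
Let $\X$ be a normalized strong $\CD(K,\infty)$ space, or a limit in concentration of such spaces, and assume that $\operatorname{diam}(\X)\le D$. Then for every Borel set $A$ and every bounded Lipschitz function $g$:
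\begin{align*}
\mm^+(A)&\ge\mathcal I_{K,D}(v)&&\text{if }\mm(A)=v\in(0,1),\\
\int(\lip\,g)^p\,\d\mm&\ge\lambda_{p,K,D}\int|g|^p\,\d\mm&&\text{if }\int|g|^{p-2}g\,\d\mm=0,\\
2\int(\lip\,g)^2\,\d\mm&\ge\alpha_{K,D}\int g^2\log g^2\,\d\mm&&\text{if }\int g^2\,\d\mm=1.
\end{align*}
The constants are optimal, already among $\RCD(K,\infty)$ spaces.
\end{thm}

\begin{proof}
By Theorem \ref{thm:stab} we can localize the functions $1_A-v$, $|g|^{p-2}g$ and $g^2-1$ respectively. Almost every needle then satisfies the same constraint as $\mm$. Dirac masses cannot occur in the first case, and they make the right hand side vanish in the other two. Every other needle is isometric to an element of $\LC_{K,D}$, and thus satisfies the corresponding inequality.

Restricting to a needle can only shrink neighbourhoods and decrease pointwise Lipschitz constants. So it suffices to integrate with respect to $\pp$, using Fatou's lemma in the first case. Optimality holds because the one dimensional spaces are themselves $\RCD(K,\infty)$.
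\end{proof}

\begin{rmk}
The profile $\mathcal I_{K,D}$ was computed by E.~Milman \cite{Mi15}: it is enough to consider the densities proportional to $e^{Hs-Ks^2/2}$ on intervals. For $K>0$ and $D=\infty$ it is the Gaussian profile, so Theorem \ref{thm:ineq} extends the isoperimetric inequality of \cite{AM16} to spaces which are not infinitesimally Hilbertian. For $K=0$ and $p=2$ one has $\lambda_{2,0,D}=\pi^2/D^2$, the Payne--Weinberger constant. For limit spaces, only the diameter of the limit enters, and not those of the approximating spaces.
\end{rmk}

Convergence in concentration is defined through Lipschitz functions, while the heat flow is governed by integrals of gradients. Our last result compares the two: a function whose gradient exceeds $L$ only a little in $L^1$ is close to an $L$-Lipschitz function, with a linear and dimension-free estimate. Put
\[
\mathfrak h_{K,D}:=\inf_{v\in(0,1)}\frac{\mathcal I_{K,D}(v)}{\min\{v,1-v\}}.
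\]
For instance, $\mathfrak h_{K,\infty}=\sqrt{2K/\pi}$ for $K>0$, and $\mathfrak h_{0,D}=2/D$.

\begin{thm}\label{thm:lip}
Let $\X$ be a normalized strong $\CD(K,\infty)$ space with $\operatorname{diam}(\X)\le D$, and assume that $K>0$ or $D<\infty$. Then for every Lipschitz function $g$ and every $L\ge0$
\[
\mathfrak h_{K,D}\,\inf_{w\in\Lip_L(\X)}\|g-w\|_{L^1(\mm)}\le\int(\lip\,g-L)^+\,\d\mm.
\]
The constant is optimal.
\end{thm}

\begin{proof}
Under our assumptions $\mm$ has finite first moment (for $K>0$ see \cite{St06}). So $\Lip_L(\X)$ is a convex subset of $L^1(\mm)$, invariant under the addition of constants. By the Hahn--Banach theorem, the distance of $g$ from it is the supremum of
\[
\int fg\,\d\mm-\sup_{w\in\Lip_L(\X)}\int fw\,\d\mm
\]
over all $f$ with $|f|\le1$ and zero mean. Fix such an $f$ and let $u$ be as in Theorem \ref{thm:loc}. The quantity above is then $\int f(g-Lu)\,\d\mm$.

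For $\qq$-a.e.\ $\gamma$, the function $F_\gamma(s):=\int_{\{u>s\}}f\,\d\mm_\gamma=-\int_{\{u<s\}}f\,\d\mm_\gamma$ satisfies
\[
0\le\mathfrak h_{K,D}F_\gamma(s)\le\mathfrak h_{K,D}\min\big\{\mm_\gamma(\{u>s\}),\mm_\gamma(\{u<s\})\big\}\le e^{-V_\gamma(s)}.
\]
The last step is the isoperimetric inequality for half-lines. Integrating by parts, we get
\[
\mathfrak h_{K,D}\int f(g-Lu)\,\d\mm_\gamma=\mathfrak h_{K,D}\int_{I_\gamma}F_\gamma\,\big((g\circ\gamma)'-L\big)\,\d s\le\int(\lip\,g-L)^+\,\d\mm_\gamma.
\]
Since $f=0$ a.e.\ on $Z$, the inequality follows by integrating in $\gamma$.

For $L=0$ the statement is the functional form of Cheeger's isoperimetric inequality. Its best constant over the one dimensional spaces in $\LC_{K,D}$ is $\mathfrak h_{K,D}$, which shows optimality.
\end{proof}

\end{document}
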